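\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Err}{\operatorname{Err}}

\title{\Large\bf Dimension-free estimates for Hamilton--Jacobi--Bellman equations\\ and convergence of residual methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Aleksandrov--Krylov, Krylov--Safonov and Evans--Krylov estimates hold with exponents and constants independent of the space dimension. Lebesgue measure is replaced by Gaussian measure, and the uniformly positive diffusion matrix is assumed to stay within a bounded Frobenius distance of the identity. This distance need not be small. We apply the estimates to kernel and neural-network methods for Hamilton--Jacobi--Bellman equations with controlled diffusion on $\R^d$. The residual at Gaussian sample points bounds the distance to the viscosity solution, with a dimension-free exponent and without any regularity of that solution. For smooth data, empirical residual minimization reaches any fixed accuracy with a number of unknowns and samples that is polynomial in $d$. The proofs rest on a differential inequality for an optimal partial transport cost between the law of an It\^o process and the heat kernel.
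\end{abstract}

\section{Introduction}\label{sec:1}

This paper concerns the Hamilton--Jacobi--Bellman (HJB) equation
\begin{equation}\label{eq:hjb}
\left\{
\begin{aligned}
&\partial_tv+\inf_{a\in A}\bigl\{\tfrac12\tr(\Sigma(t,x,a)D^2v)+b(t,x,a)\cdot Dv+f(t,x,a)\bigr\}=0
 \quad\text{in }[0,T)\times\R^d,\\
&v(T,\cdot)=g,
\end{aligned}
\right.
\end{equation}
with $\Sigma=\sigma\sigma^{\mathsf T}$, when the dimension $d$ is large. Mesh-free methods such as physics-informed neural networks and the deep Galerkin method \cite{RPK,SS} are designed for this regime. They minimize the residual of \eqref{eq:hjb} at sample points. We ask whether a small sampled residual forces a small error uniformly in $d$, and whether a small residual can be attained by a trial class of moderate size.

Nakano \cite{Nak} proves error bounds for kernel and network versions of the method. His bounds allow degenerate diffusions, but they contain the loss to the power $1/(d+3)$ and require a constraint in a Sobolev space of order larger than $3+(d+1)/2$. His convergence theorems assume that $v$ belongs to such a space. Wang, Li, He and Wang \cite{WLHW} show that stability with respect to the Lebesgue $L^p$ norm of the residual can fail for $p\le d/4$. Zhao and Long \cite{ZL} work with a stability estimate under a sampling diffusion whose constant may depend on the equation and the trial class. Complexity bounds polynomial in $d$ are known for semilinear equations \cite{HJK,HJKN}.

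The obstacle lies in the underlying PDE theory. The occupation estimate of Aleksandrov and Krylov \cite[Chapter~2]{Kry80} uses the exponent $d+1$. The H\"older exponents of Krylov--Safonov \cite{KS} and Evans--Krylov \cite{Eva,Kry87} come from covering arguments and depend on $d$. Estimates in infinite dimensions are available for H\"older continuous diffusion coefficients \cite{BP,CDP} and for perturbations of the drift \cite{BKS}. They do not apply to the linearization of \eqref{eq:hjb}, whose diffusion matrix has no a priori modulus of continuity. We know of no earlier dimension-free version of the three estimates for a general ellipticity ratio.

We show that the role of the dimension can be taken by
\[
 \fd(\Sigma):=\tr\Sigma-d-\log\det\Sigma ,
\]
which is twice the integrand of Gantert's specific relative entropy \cite{BB,Gan}. Our results are the following.
\begin{enumerate}
\item[(i)] \emph{Occupation estimates} (Section~\ref{sec:2}). If $\fd(\Sigma)$ and the drift are bounded, the occupation measure of an It\^o process is comparable with that of Brownian motion, from above and from below, up to powers independent of $d$ (Theorem~\ref{thm:occ}).
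\item[(ii)] \emph{Regularity} (Section~\ref{sec:3}). Theorem~\ref{thm:KS} is a dimension-free Krylov--Safonov estimate. Theorem~\ref{thm:EK} is a dimension-free Evans--Krylov estimate for \eqref{eq:hjb}.
\item[(iii)] \emph{Residual methods} (Section~\ref{sec:4}). Theorem~\ref{thm:res} and Corollary~\ref{cor:emp} bound the error by the population and empirical losses, with exponents and constants independent of $d$. Theorem~\ref{thm:conv} gives convergence with polynomially many unknowns and samples, under assumptions on the data alone.
\end{enumerate}

No smallness or Cord\`es condition, as used in \cite{SmS}, is imposed. There are three limitations. The equation must be uniformly parabolic. The degree of the polynomial in Theorem~\ref{thm:conv} grows with the accuracy. We do not analyze the training algorithm.

Several ideas in the proofs have precedents. We use the partial transport problem of Caffarelli and McCann \cite{CM}. The Jacobian computation follows the transport proofs of Gaussian inequalities \cite{CE} and is related to the weighted Aleksandrov--Bakelman--Pucci estimate of \cite{WZ}. Higher integrability of Green's functions in fixed dimension is due to Fabes and Stroock \cite{FS}. Our proof of Theorem~\ref{thm:EK} is close in spirit to that of Caffarelli and Silvestre \cite{CS}, and the conformal mapping in Lemma~\ref{lem:approx} follows Eskenazis and Ivanisvili \cite{EI}.

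\smallskip\noindent\emph{Notation.}
For vectors, matrices and higher tensors, $|\cdot|$ is the square root of the sum of the squared entries. The process $W$ is a standard Brownian motion in $\R^d$, $\gamma_t$ is the law of $W_t$ or its density, and $P_th(x)=\E h(x+W_t)$. We put
\[
 \cD:=\partial_t+\tfrac12\Delta,\qquad Y(\varphi):=(\cD\varphi,D\varphi,D^2\varphi).
\]
The quadratic Wasserstein distance is $\mathcal W_2$.

\section{Setting and occupation estimates}\label{sec:2}

\subsection{Problem setting}

Put $c:=(f,b,\frac12(\Sigma-I))$. We use the following conditions.
\begin{enumerate}
\item[(A1)] The set $A$ is compact. The functions $b,\sigma,f$ are bounded and continuous on $\R\times\R^d\times A$, and Lipschitz in $x$ uniformly in $(t,a)$. The function $g$ is bounded and Lipschitz.
\item[(A2)] There are $\lambda\in(0,1]$ and $C_1\ge1$ with $\Sigma\ge\lambda I$, $|\Sigma-I|\le C_1$ and $|b|\le C_1$.
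\item[(A3)] We have $c(\cdot,\cdot,a)\in C^{1,2}$ and $g\in C^3$, with
\begin{gather*}
 |c|+|Dc|+|D^2c|+|\cD c|\le C_1,\qquad |g|+|Dg|+|D^2g|+|D^3g|\le C_1,\\
 \E\sup_{a\in A}|c(t+r,x+W_r,a)-c(t,x,a)|\le C_1\sqrt r,\qquad r>0 .
\end{gather*}
\end{enumerate}
The bounds in (A1) never enter our estimates. For fixed $d$, (A2) just says that the equation is uniformly parabolic. Since $y-\log(1+y)\le y^2/(2\min\{1,1+y\})$, it implies $\fd(\Sigma)\le C_1^2/(2\lambda)$. Condition (A3) is used only in Sections~\ref{sec:3.2} and~\ref{sec:4.3}. Its last line follows from its first, after enlarging $C_1$, if $A$ has a fixed finite number of elements or if $c=c'(a)+c''(t,x)$.

Let $v$ be the value function of the control problem with drift $b$, volatility $\sigma$ and costs $f,g$. It is the unique bounded continuous viscosity solution of \eqref{eq:hjb} \cite{FlS}. A \emph{trial function} is a continuous $\varphi$ on $[0,T]\times\R^d$ that is $C^{1,2}$ except at finitely many times and, together with these derivatives, has polynomial growth. Its residual and terminal mismatch are
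\[
 r(\varphi):=\cD\varphi+\min_{a\in A}c(\cdot,\cdot,a)\cdot(1,D\varphi,D^2\varphi),\qquad e(\varphi):=\varphi(T,\cdot)-g .
\]

\begin{lem}[verification]\label{lem:ver}
Assume \textnormal{(A1)}. For every trial function $\varphi$,
\[
 |v-\varphi|(t,x)\le\sup\Bigl\{\E\int_t^T|r(\varphi)|(s,X_s)\,ds+|\E\,e(\varphi)(X_T)|\Bigr\},
\]
where the supremum is over the controlled processes $X$ starting from $(t,x)$.
\end{lem}
\begin{proof}
By It\^o's formula, the cost of a control minus $\varphi(t,x)$ equals
$\E\int_t^T(r(\varphi)(s,X_s)+\Delta_s)\,ds-\E\,e(\varphi)(X_T)$,
where $\Delta_s\ge0$ is the excess of the chosen control over the minimum defining $r(\varphi)$. This gives the lower bound for $v-\varphi$. For the upper bound, choose a minimizing control at each point of a time grid and hold it until the next one. By local uniform continuity and the moment bounds for $X$, $\E\int\Delta_s\,ds\to0$ with the mesh.
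\end{proof}

\subsection{Two-sided occupation estimates}

The next theorem is the basis of all our results.

\begin{thm}\label{thm:occ}
Let $X_t=\int_0^tb_s\,ds+\int_0^t\sigma_s\,dB_s$ take values in $\R^d$, where $B$ is a Brownian motion and $b,\sigma$ are progressively measurable. Suppose that $\fd(\sigma_s\sigma_s^{\mathsf T})\le D_0$ and $|b_s|\le\beta$, and let $K\ge D_0+4T\beta^2$. Let $\mu$ and $\nu$ be the laws of $(\tau,X_\tau)$ and $(\tau,W_\tau)$, where $\tau$ is an independent uniform time in $[0,T]$. Then, for all Borel $h\ge0$ and all Borel sets $E\subset[0,T]\times\R^d$,
\begin{align}
 \int h\,d\mu&\le8\,\|h\|_{L^p(\nu)},\qquad p=6K+7,\label{eq:up}\\
 \mu(E)&\ge c_0\,\nu(E)^{q_0},\label{eq:low}
\end{align}
where $c_0,q_0>0$ depend only on $K$.
\end{thm}

We first take $b,\sigma$ to be left-continuous step processes, and $\delta>0$ with $K\ge D_0+4(T+\delta)\beta^2$. Write $\theta=t+\delta$ and
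\[
 \rho_t(x):=\E\gamma_\delta(x-X_t),\qquad G(t,x):=\rho_t(x)/\gamma_\theta(x).
\]
Let $\nu_\delta$ be the probability measure on $[0,T]\times\R^d$ proportional to $\theta^{-3/4}dt\,\gamma_\theta(dx)$. Then $G\nu_\delta$ is also a probability measure. Define
\[
 k(u):=u(3K+2-\log u)-2K-2,\qquad u>0 .
\]
For $s>1$ let $k_s=k$ on $[1,\infty)$ and $k_s=k^+$ on $(0,1)$. For $s<1$ let $k_s=k$ on $(0,1]$ and $k_s=k^+$ on $(1,\infty)$. Since $k(1)=K\ge0$, each $k_s$ is continuous.

\begin{lem}[level-set inequality]\label{lem:level}
For every $s>0$ with $s\ne1$, we have $\int k_s(G/s)\,d\nu_\delta\ge0$.
\end{lem}
\begin{proof}
Let $J(t)$ be the minimum of $\int\frac12|x-y|^2d\pi$ over measures $\pi$ of mass $\min\{1,s\}$ whose marginals are at most $\rho_t$ and $s\gamma_\theta$. Then $J(0)=0$. Gluing $\pi$ with couplings of the marginals at nearby times shows that $J$ is continuous. Fix $t\in(0,T]$.

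Step 1. We describe the optimal plan. Add to the side of smaller mass an extra point, which carries the missing mass and has zero transport cost. Kantorovich duality \cite[Theorem~5.10]{V2}, with the potential normalized to vanish at that point, gives finite functions
\[
 w(x)=\inf_y\{\tfrac12|x-y|^2-\psi(y)\},\qquad \psi(y)=\inf_x\{\tfrac12|x-y|^2-w(x)\},
\]
with $w\le0\le\psi$ if $s<1$ and $\psi\le0\le w$ if $s>1$, such that
\begin{equation}\label{eq:dual}
 J(t')\ge\int w\,d\rho_{t'}+s\int\psi\,d\gamma_{t'+\delta}\quad\text{for all }t',\text{ with equality at }t'=t .
\end{equation}
(By the signs, the extra point can be omitted from the infima.) The functions $\phi=\frac12|x|^2-w$ and $\phi^*=\frac12|y|^2-\psi$ are convex. The formulas for $w$ and $\psi$ show that they have the same zero set. Let $\Omega$ be its complement.

The optimal $\pi$ is concentrated on pairs with $y=x-Dw(x)$ and $x=y-D\psi(y)$. No mass in $\Omega$ is exchanged with the extra point. Outside $\Omega$ we have $Dw=D\psi=0$ a.e., so there $\pi$ is carried by the diagonal. Consequently $D\phi$ pushes $1_\Omega\rho_t$ forward to $s1_\Omega\gamma_\theta$, and, up to null sets,
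\begin{equation}\label{eq:Omega}
 \int_\Omega(G-s)\,d\gamma_\theta=0,\qquad \{G>s\}\subset\Omega\ \text{ if }s>1,\qquad\{G<s\}\subset\Omega\ \text{ if }s<1 .
\end{equation}

Both $D\phi$ and $D\phi^*$ grow at most linearly, which justifies the integrations below. Indeed, if $z=D\phi(x)\ne0$, monotonicity gives $|D\phi|\ge|z|/3$ on the unit ball centered at $x+2z/|z|$. The $\rho_t$-measure of this ball is at least $e^{-C(1+|x|^2)}$. On the other hand, the image of $\rho_t$ under $D\phi$ is at most $\rho_t+s\gamma_\theta$, which has Gaussian tails. Hence $|z|\le C(1+|x|)$. The argument for $\phi^*$ is the same. These constants may depend on $d$ and $\delta$.

Step 2. We differentiate $J$. Define $\bar\Sigma$ and $\bar b$ by
\[
 \bar\Sigma\rho_t=\E[\sigma_t\sigma_t^{\mathsf T}\gamma_\delta(\cdot-X_t)],\qquad
 \bar b\rho_t=\E[b_t\gamma_\delta(\cdot-X_t)].
\]
By convexity, $\fd(\bar\Sigma)\le D_0$ and $|\bar b|\le\beta$. Let $M$ be the Aleksandrov Hessian of $\phi$. Then $D^2w\le(I-M)\,dx$ as matrix-valued measures, and $M=I$ a.e.\ outside $\Omega$. Let $J^-(t)$ be the upper left Dini derivative of $J$. By \eqref{eq:dual}, it is at most the left derivative of the right-hand side of \eqref{eq:dual}. It\^o's formula for $P_\delta w(X)$ and the identity $\partial_\theta\int\psi\,d\gamma_\theta=(2\theta)^{-1}\int y\cdot D\psi\,d\gamma_\theta$ therefore give
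\[
 2J^-(t)\le2\int_\Omega\bar b\cdot Dw\,d\rho_t+\int_\Omega\tr\bigl(\bar\Sigma(I-M)\bigr)\,d\rho_t+\frac1\theta\int y\cdot(y-x)\,d\pi .
\]
The Monge--Amp\`ere equation $\rho_t(x)=s\gamma_\theta(y)\det M(x)$, with $y=D\phi(x)$, holds a.e.\ in $\Omega$ \cite[Theorem~4.8]{V1}. Since $\tr(\bar\Sigma M)-d\ge\log\det(\bar\Sigma M)$,
\[
 \tr\bigl(\bar\Sigma(I-M)\bigr)\le\fd(\bar\Sigma)-\log\det M
 \le D_0-\log\frac{G(t,x)}s-\frac{|y|^2-|x|^2}{2\theta}.
\]
The quadratic terms combine to $\frac12|x-y|^2/\theta$, whose integral is $J/\theta$. For the drift, use $2\beta|Dw|\le|Dw|^2/(4\theta)+4\theta\beta^2$ and $\int|Dw|^2d\rho_t=2J$. We obtain
\begin{equation}\label{eq:key}
 2J^-(t)\le\frac{3J(t)}{2\theta}+\int_\Omega\Bigl(K-\log\frac Gs\Bigr)G\,d\gamma_\theta .
\end{equation}

Step 3. Add $(2K+2)\int_\Omega(G-s)\,d\gamma_\theta=0$ to the last integral. It becomes $s\int_\Omega k(G/s)\,d\gamma_\theta$, which is at most $s\int k_s(G/s)\,d\gamma_\theta$ by \eqref{eq:Omega}. Thus the upper left Dini derivative of $2\theta^{-3/4}J$ is at most
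\[
 s\,\theta^{-3/4}\int k_s(G/s)\,d\gamma_\theta .
\]
This function of $t$ is bounded above, and it is upper semicontinuous by Fatou's lemma. We may therefore integrate over $[0,T]$. Since $J(0)=0\le J(T)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:occ}]
Note that $k\le-\frac12$ on $(0,\frac12]$, that $k<0$ on $[e^{3K+2},\infty)$, and that $k\le e^{3K+1}$ everywhere.

Step 1. For $s>1$ we have $k_s(u)\le u(3K+2-\log u)1_{\{u>1/2\}}$. Regard $\xi=\log G$ as a random variable under $G\nu_\delta$, and put $m(z)=\E(\xi-z)^+$ and $\kappa=3K+3$. Lemma~\ref{lem:level} with $s=2e^z$ gives
\[
 m(z)\le\kappa\,\mathbb P(\xi>z)=-\kappa\,m'(z),\qquad z\ge0,
\]
where $m'$ is the right derivative. Hence $m(z)\le\kappa e^{-z/\kappa}$. With $\epsilon=1/(2\kappa)$,
\[
 \int G^{1+\epsilon}d\nu_\delta\le\E e^{\epsilon\xi^+}=1+\epsilon m(0)+\epsilon^2\int_0^\infty e^{\epsilon z}m(z)\,dz\le2 .
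\]
The exponent conjugate to $1+\epsilon$ is $p$, so $\int hG\,d\nu_\delta\le2\|h\|_{L^p(\nu_\delta)}$.

Step 2. Put $F(s)=\nu_\delta(G\le s)$. For $s<1$, Lemma~\ref{lem:level} gives
\[
 F(s/2)\le2e^{3K+1}\bigl(F(se^{3K+2})-F(s/2)\bigr).
\]
By iteration, $F(s)\le Cs^\vartheta$, with $C,\vartheta>0$ depending only on $K$. For $0\le h\le1$ we have $\int hG\,d\nu_\delta\ge s(\int h\,d\nu_\delta-Cs^\vartheta)$. Optimizing in $s$ gives $\int hG\,d\nu_\delta\ge c(\int h\,d\nu_\delta)^{1+1/\vartheta}$.

Step 3. Let $h$ be bounded and continuous, and suppose first that $K>D_0+4T\beta^2$. Let $\delta\to0$. Then approximate general coefficients in $L^2$ by step processes, projected onto the compact set of admissible values. With $\omega(t)=\frac14(T/t)^{3/4}$ we obtain
\[
 \int h\omega\,d\mu\le2\Bigl(\int h^p\omega\,d\nu\Bigr)^{1/p},\qquad
 \int h\omega\,d\mu\ge c\Bigl(\int h\omega\,d\nu\Bigr)^{1+1/\vartheta},
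\]
the second for $0\le h\le1$. If $K=D_0+4T\beta^2$, approach $K$ from above in the first inequality and use $K+1$ in the second. Both inequalities extend to Borel $h$ by approximation. The first, applied to $h/(4\omega)$, gives \eqref{eq:up}. The second gives \eqref{eq:low}, because $\omega\ge\frac14$ and $\int_E\omega\,d\mu\le C\mu(E)^{1/5}$ by H\"older's inequality.
\end{proof}

\begin{rem}\label{rem:sharp}
Take $b=0$, let $\sigma\sigma^{\mathsf T}$ be diagonal with $j$ entries equal to $2$ and the others equal to $1$, and let $E=\{x_1^2+\dots+x_j^2\ge3jt/2\}$. Then $D_0=j(1-\log2)$, $\mu(E)\to1$ as $j\to\infty$, and $\nu(E)\le e^{-cj}$. So an estimate \eqref{eq:up} with a universal constant requires $p\ge cD_0$. The case $j=d$ shows that bounds on the eigenvalues of $\Sigma$ alone allow no dimension-free estimate.
\end{rem}

\section{Dimension-free regularity}\label{sec:3}

\subsection{The Krylov--Safonov estimate}

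Let $\Sigma(t,x)$ and $b(t,x)$ be continuous and uniformly Lipschitz in $x$, with $\fd(\Sigma)\le D_0$ and $|b|\le\beta$. Let $K\ge D_0+4T\beta^2$, and let $X^{t,x}$ solve $dX=b\,ds+\Sigma^{1/2}dW$ with $X_t=x$. Since $(\sqrt y-1)^2\le y-1-\log y$,
\begin{equation}\label{eq:sync}
 \E\bigl|X^{t,x}_{t+r}-x-(W_{t+r}-W_t)\bigr|^2\le2Kr .
\end{equation}

A Brownian increment has length of order $\sqrt{dr}$, so a H\"older estimate in $x$ does not by itself control a vector-valued function along Brownian paths. The following theorem gives both kinds of continuity.

\begin{thm}\label{thm:KS}
There are $\alpha_0\in(0,\frac12]$ and $C$, depending only on $K$, with the following property. Let $U$ be a bounded continuous function on $\R^d$ with values in any Euclidean space, and put $u(t,x)=\E U(X^{t,x}_T)$. Then, for $0\le t<T$ and $0<r\le T-t$,
\begin{align}
 |u(t,x)-u(t,y)|&\le C\|U\|_\infty\Bigl(\frac{|x-y|^2}{T-t}\Bigr)^{\alpha_0},\label{eq:KS1}\\
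 \bigl(\E|u(t+r,\Xi)-u(t,x)|^2\bigr)^{1/2}&\le C\|U\|_\infty\Bigl(\frac r{T-t}\Bigr)^{\alpha_0},\label{eq:KS2}
\end{align}
where $\Xi$ is either $x+W_r$ or $X^{t,x}_{t+r}$.
\end{thm}
\begin{proof}
In Steps 1--3, $U$ is scalar and $\|U\|_\infty\le1$. By approximation we may take $U$ Lipschitz, so that $u$ is Lipschitz in $x$.

Step 1. Let $0<r=|x-y|^2\le(T-t)/2$. Let $\mu,\mu'$ be the normalized occupation measures of $X=X^{t,x}$ and $X'=X^{t,y}$ on $[t,t+r]\times\R^d$. Let $\nu,\nu'$ be those of Brownian motions started at $x$ and $y$. Choose $E$ so that $\mu\wedge\mu'$ has mass $\mu(E)+\mu'(E^c)$.

If $\nu(E)\ge\frac12$, then $\mu(E)$ is bounded below by \eqref{eq:low}. Otherwise $\nu(E^c\cap\{s\ge t+r/4\})\ge\frac14$. Since $\int\gamma_s(z-x)^2/\gamma_s(z-y)\,dz=e^{r/s}$, the Cauchy--Schwarz inequality gives $\nu'(E^c)\ge e^{-4}/16$, and \eqref{eq:low} bounds $\mu'(E^c)$ below. Hence $m:=\frac12(\mu\wedge\mu')$ has mass $\bar m\in[c,\frac12]$, with $c=c(K)>0$.

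Step 2. Put
\[
 \zeta=\frac1r\int_t^{t+r}\frac{dm}{d\mu}(s,X_s)\,ds\in[0,\tfrac12],\qquad V=u(t+r,\cdot),
\]
and define $\zeta'$ in the same way from $X'$ and $\mu'$. Since $u(s,X_s)$ and $u(s,X'_s)$ are martingales,
$\E[\zeta V(X_{t+r})]=\int u\,dm=\E[\zeta'V(X'_{t+r})]$. Therefore
\[
 u(t,x)-u(t,y)=(1-\bar m)\bigl(\E_{\mathbb Q}V(X_{t+r})-\E_{\mathbb Q'}V(X'_{t+r})\bigr),
\]
where $\mathbb Q$ and $\mathbb Q'$ have the densities $(1-\zeta)/(1-\bar m)$ and $(1-\zeta')/(1-\bar m)$. These are at most $2$.

Talagrand's inequality \cite{Tal} bounds $\mathcal W_2^2(\cdot,\gamma_r)$ by $2r$ times the relative entropy. So under $\mathbb Q$ and under $\mathbb Q'$, the law of $W_{t+r}-W_t$ is within $\mathcal W_2$-distance $\sqrt{2r\log2}$ of $\gamma_r$. With \eqref{eq:sync}, the $\mathbb Q$-law of $X_{t+r}$ and the $\mathbb Q'$-law of $X'_{t+r}$ are within distance $\sqrt{C_0r}$, where $C_0=C_0(K)$.

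Choose $\alpha_0\in(0,\frac12]$ with $(1-c)(2C_0)^{\alpha_0}<1$. Let $S<\infty$ be the supremum of
\[
 (T-t)^{\alpha_0}|u(t,x)-u(t,y)|/|x-y|^{2\alpha_0}.
\]
If $|x-y|^2\le(T-t)/2$, the above and Jensen's inequality bound this ratio by $(1-c)(2C_0)^{\alpha_0}S$. Otherwise it is at most $4$. Hence $S\le4$, which is \eqref{eq:KS1}.

Step 3. In \eqref{eq:KS2} we may assume $r\le(T-t)/2$. Then $V=u(t+r,\cdot)$ is $2\alpha_0$-H\"older with constant $S'\le C(T-t)^{-\alpha_0}$. By inf-convolution, $V$ is uniformly within $S'r^{\alpha_0}$ of a function with Lipschitz constant $S'r^{\alpha_0-1/2}$. The Gaussian Poincar\'e inequality shows that $V(x+W_r)$ has standard deviation at most $CS'r^{\alpha_0}$. By \eqref{eq:sync}, replacing $x+W_{t+r}-W_t$ by $X_{t+r}$ changes this variable by at most $CS'r^{\alpha_0}$ in $L^2$. Since $u(t,x)=\E V(X_{t+r})$, \eqref{eq:KS2} follows.

Step 4. For vector-valued $U$, \eqref{eq:KS1} follows by testing with unit vectors. For \eqref{eq:KS2} we use the little Grothendieck inequality \cite[Section~5]{Pis}: a bounded operator $\mathcal S$ from a space of continuous functions on a compact set into a Hilbert space satisfies
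\[
 \sum_i\|\mathcal SU_i\|^2\le\frac\pi2\|\mathcal S\|^2\Bigl\|\sum_iU_i^2\Bigr\|_\infty .
\]
Apply it to the map $U\mapsto u(t+r,\Xi)-u(t,x)$ from $C_b(\R^d)$, which is such a space, into $L^2(\mathbb P)$.
\end{proof}

\subsection{The Evans--Krylov estimate}\label{sec:3.2}

From now on, constants depend only on $\lambda$, $C_1$ and $T$. The next theorem shows that the value function is a classical solution, uniformly in the dimension.

\begin{thm}\label{thm:EK}
Assume \textnormal{(A1)}--\textnormal{(A3)}. Then $v\in C^{1,2}([0,T)\times\R^d)$. There are $\alpha\in(0,\frac12]$ and $C$ such that $Y=Y(v)$ satisfies $|Y|\le C$ and, for $0\le t<t+r<T$,
\begin{align}
 |Y(t,x)-Y(t,y)|&\le C\Bigl(\frac{|x-y|^2}{T-t}\Bigr)^{\alpha},\label{eq:EK1}\\
 \bigl(\E|Y(t+r,x+W_r)-Y(t,x)|^2\bigr)^{1/2}&\le C\Bigl(\frac r{T-t}\Bigr)^{\alpha}.\label{eq:EK2}
\end{align}
\end{thm}
\begin{proof}
Step 1. We regularize. Mollify $c$ and $g$, which preserves (A2) and (A3). For a finite set $A'\subset A$ and $\eta>0$, define, for $y=(y_0,y_1,y_2)$,
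\[
 \fm(t,x,y):=y_0-\eta\log\Bigl(\frac1{\#A'}\sum_{a\in A'}\exp\bigl(-c(t,x,a)\cdot(1,y_1,y_2)/\eta\bigr)\Bigr).
\]
The equation $\fm(t,x,Y(v))=0$ with $v(T,\cdot)=g$ is a uniformly parabolic Bellman equation with smooth data, whose controls are the probability vectors on $A'$. By \cite[Section~6.4]{Kry87} and Schauder theory, it has a bounded solution with bounded derivatives of all orders. Until Step 5, $v$ denotes this solution and $Y=Y(v)$.

The function $\fm$ is $C$-Lipschitz in $y$, and $|\fm(t,x,0)|\le C$. For a matrix $N\ge0$ put $\widehat N=(\frac12\tr N,0,N)$, so that $|\widehat N|\le2\tr N$. With $\Lambda=1+C_1$,
\begin{equation}\label{eq:ell}
 \tfrac\lambda2\tr N\le\fm(t,x,y+\widehat N)-\fm(t,x,y)\le\tfrac\Lambda2\tr N .
\end{equation}

Put $w^a=\cD v+c(\cdot,\cdot,a)\cdot(1,Dv,D^2v)$ and $\pi_a=e^{-w^a/\eta}/\#A'$. The equation says $\sum_a\pi_a=1$. Differentiating it gives
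\[
 \sum_a\pi_aDw^a=0,\qquad
 \sum_a\pi_aD^2w^a=\cN:=\frac1\eta\sum_a\pi_aDw^a\otimes Dw^a\ge0,\qquad
 \sum_a\pi_a\cD w^a=\tfrac12\tr\cN .
\]
Let $L=\partial_t+\sum_a\pi_a\bigl(\frac12\tr(\Sigma(\cdot,\cdot,a)D^2)+b(\cdot,\cdot,a)\cdot D\bigr)$. Expand the left-hand sides by the product rule. The terms in which no derivative falls on $c$ form $LY$. The others are bounded by (A3) and the Cauchy--Schwarz inequality. Thus
\begin{equation}\label{eq:LY}
 LY=\widehat\cN+\mathcal E,\qquad|\mathcal E|\le C(1+|Y|+|DY|).
\end{equation}

Let $X$ be the diffusion generated by $L$. Theorem~\ref{thm:KS} applies to it with $K\le C$. For $t\le t'\le T$ and $X_t=x$, define
\[
 H(t,x;t')=\E Y(t',X_{t'}),\qquad
 Q(t,x;t')=\E\int_t^{t'}\tr\cN\,ds,\qquad
 \mathfrak e(t,x;t')=\E\int_t^{t'}|\mathcal E|\,ds .
\]
By It\^o's formula, $H-Y$ differs from $\E\int_t^{t'}\widehat\cN\,ds$ by at most $\mathfrak e$. Since $\fm(t,x,Y)=0$, \eqref{eq:ell} gives
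\begin{equation}\label{eq:comp}
 |H-Y|\le2Q+\mathfrak e,\qquad
 \tfrac\lambda2Q-C\mathfrak e\le\fm(t,x,H)\le\tfrac\Lambda2Q+C\mathfrak e .
\end{equation}

Step 2. We bound $Y$. Let $\bar y(t)=1+\sup_{[t,T]\times\R^d}|Y|$, so that $\bar y(T)\le C$. Let $r=t'-t\le1$, and let $\bar Q,\bar{\mathfrak e}$ be the suprema of $Q(\cdot;t')$ and $\mathfrak e(\cdot;t')$ over $[t,t']\times\R^d$. Since $|H|\le\bar y(t')$, \eqref{eq:comp} gives
\[
 \bar Q+\bar y(t)\le C(\bar y(t')+\bar{\mathfrak e}).
\]
It\^o's formula for $|Y|^2$ gives, for every starting point in $[t,t']\times\R^d$,
\[
 \lambda\,\E\int|DY|^2ds\le\bar y(t)^2+2\bar y(t)(2\bar Q+\bar{\mathfrak e})\le C(\bar y(t')+\bar{\mathfrak e})^2 .
\]
By \eqref{eq:LY}, $\bar{\mathfrak e}\le C\sqrt r\,(\bar y(t')+\bar{\mathfrak e})$. So there is a constant $r_*\in(0,1]$ such that $r\le r_*$ implies $\bar{\mathfrak e}\le C\sqrt r\,\bar y(t')$ and $\bar Q+\bar y(t)\le C\bar y(t')$. Iterating at most $\lceil T/r_*\rceil$ times,
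\begin{equation}\label{eq:apriori}
 |Y|\le C,\qquad\text{and}\qquad Q\le C,\quad\mathfrak e\le C\sqrt{t'-t}\quad\text{for }t'-t\le r_* .
\end{equation}

Step 3. We show that $Q$ decays at small scales. Fix $t_*<T$ and put $R=\min\{r_*,T-t_*\}$. For $N\ge2$ to be chosen, let
\[
 t_k=t_*+RN^{-k},\quad H_k=H(\cdot;t_k),\quad Q_k=Q(\cdot;t_k),\quad
 s_k=N^{-k/2}+\sup_{[t_*,t_k]\times\R^d}Q_k .
\]
The constants below are independent of $N$ until $N$ is fixed. We have $H_k=H_0-\sum_{j<k}(H_j-H_{j+1})$. Before time $t_{j+1}$, the function $H_j-H_{j+1}$ solves $Lu=0$ with terminal value $(H_j-Y)(t_{j+1},\cdot)$. By \eqref{eq:comp} and \eqref{eq:apriori}, this value is bounded by $Cs_j$. Applying \eqref{eq:KS2} to each term gives, for $t_*\le t\le t+r\le t_{k+1}$,
\begin{equation}\label{eq:Hk}
 \bigl(\E|H_k(t+r,\Xi)-H_k(t,x)|^2\bigr)^{1/2}\le C\epsilon_k,\qquad
 \epsilon_k:=N^{-\alpha_0k}+\sum_{j<k}s_jN^{-\alpha_0(k-j)} .
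\end{equation}

Start $X$ at $(t,x)$ with $t\in[t_*,t_{k+1}]$, and write $Z=(t_{k+1},X_{t_{k+1}})$. By (A3) and \eqref{eq:sync}, for each fixed $y$,
\[
 \E|\fm(Z,y)-\fm(t,x,y)|\le C(1+|y|)N^{-k/2}.
\]
Combining this with \eqref{eq:comp}, \eqref{eq:Hk} and $N^{-k/2}\le\epsilon_k$,
\[
 \tfrac\Lambda2\E Q_k(Z)\ge\E\,\fm(Z,H_k(Z))-C\epsilon_k
 \ge\fm(t,x,H_k(t,x))-C\epsilon_k\ge\tfrac\lambda2Q_k(t,x)-C\epsilon_k .
\]
The Markov property gives $Q_{k+1}(t,x)=Q_k(t,x)-\E Q_k(Z)$. Hence
\[
 s_{k+1}\le(1-\lambda/\Lambda)s_k+C_2\epsilon_k
\]
for a constant $C_2$. Put $q=1-\lambda/(2\Lambda)$, and fix $N$ so large that $C_2\sum_{i\ge1}(N^{-\alpha_0}/q)^i\le\lambda/(4\Lambda)$. If $C_3\ge\max\{s_0,4C_2\Lambda/\lambda\}$, induction gives $s_k\le C_3q^k$. Then also $\epsilon_k\le Cq^k$.

Step 4. Let $RN^{-k-2}<r\le RN^{-k-1}$ with $k\ge0$. Since $|Y-H_k|\le Cs_k$ on $[t_*,t_k]\times\R^d$, \eqref{eq:Hk} gives
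\[
 \bigl(\E|Y(t_*+r,x+W_r)-Y(t_*,x)|^2\bigr)^{1/2}\le Cq^k\le C(r/R)^\alpha,\qquad\alpha=\frac{\log(1/q)}{\log N}\le\alpha_0 .
\]
For $r>R/N$ the same bound follows from $|Y|\le C$. As $T-t_*\le CR$, this proves \eqref{eq:EK2}. Using \eqref{eq:KS1} in place of \eqref{eq:KS2}, with $r=|x-y|^2$, proves \eqref{eq:EK1}.

Step 5. Remove the mollification, let $A'$ become dense in $A$, and let $\eta\log\#A'\to0$. For fixed $d$, the regularized solutions are uniformly Lipschitz. By \eqref{eq:EK1} and \eqref{eq:EK2}, their $Y$ are equicontinuous on compact subsets of $[0,T)\times\R^d$. A subsequence converges to a classical solution of \eqref{eq:hjb} with the same bounds. By Lemma~\ref{lem:ver}, this solution is the value function.
\end{proof}

\section{Application to kernel and neural-network methods}\label{sec:4}

\subsection{From the residual to the error}

Fix $s_0\ge0$ and put $\gamma^t:=\gamma_{s_0+t}$; any other center can be reached by a translation. Let $\|\cdot\|_q$ and $\|\cdot\|_{q,T}$ be the norms of $L^q(T^{-1}dt\,\gamma^t(dx))$ and $L^q(\gamma^T)$. Put
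\[
 p:=7+3C_1^2/\lambda+24TC_1^2,\qquad
 \Err(\varphi):=\sup_{0\le t\le T}\|(v-\varphi)(t,\cdot)\|_{L^p(\gamma^t)} .
\]
For $s_0=0$, $\Err(\varphi)$ dominates the pointwise error $|v-\varphi|(0,0)$. The following theorem needs no regularity of $v$ and no truncation of the domain.

\begin{thm}\label{thm:res}
Assume \textnormal{(A1)} and \textnormal{(A2)}. Let $\varphi$ be a trial function, and write $r=r(\varphi)$, $e=e(\varphi)$.
\begin{enumerate}
\item[\textnormal{(i)}] If $e\in C^2$ has derivatives of polynomial growth, then
\[
 \Err(\varphi)\le C\bigl(\|r\|_p+\bigl\||e|+|De|+|D^2e|\bigr\|_{p,T}\bigr).
\]
\item[\textnormal{(ii)}] If $e$ is $\Gamma$-Lipschitz, then
\[
 \Err(\varphi)\le C\bigl(\|r\|_p+\|e\|_{p,T}+\Gamma^{2/3}\|e\|_{p,T}^{1/3}\bigr).
\]
\end{enumerate}
\end{thm}
\begin{proof}
For $h\ge0$ and every controlled process starting from $(t,x)$, \eqref{eq:up} gives
\begin{equation}\label{eq:pot}
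 \E\int_t^Th(s,X_s)\,ds\le8T^{1-1/p}\Bigl(\int_t^TP_{s-t}[h(s,\cdot)^p](x)\,ds\Bigr)^{1/p}.
\end{equation}
The $L^p(\gamma^t)$ norm of the right-hand side is at most $8T\|h\|_p$. With $h=|r|$, this bounds the first term in Lemma~\ref{lem:ver}.

For the second term let $u(s,\cdot)=P_{T-s}e$. Since $\cD u=0$, It\^o's formula and (A2) give
\[
 |\E e(X_T)|\le|u(t,x)|+C_1\E\int_t^Th(s,X_s)\,ds,\qquad h:=|Du|+|D^2u| .
\]
In case (i), $h\le P_{T-s}(|De|+|D^2e|)$, and we conclude by \eqref{eq:pot} and Jensen's inequality.

In case (ii), Gaussian integration by parts and Bessel's inequality give
\[
 h\le C\min\bigl\{\Gamma(T-s)^{-1/2},\ (T-s)^{-1}(P_{T-s}e^2)^{1/2}\bigr\}.
\]
For $\delta\in(0,T]$, integrate the first bound over $s>T-\delta$ and apply \eqref{eq:pot} to the second on $s\le T-\delta$. The total is at most $C(\Gamma\sqrt\delta+\|e\|_{p,T}/\delta)$. Optimizing in $\delta$ gives (ii).
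\end{proof}

\subsection{Empirical losses}

Draw $M$ independent samples $(t_i,x_i,x_i')$, where $t_i$ is uniform on $[0,T]$, $x_i\sim\gamma^{t_i}$ and $x_i'\sim\gamma^T$. For a function $\ell(t,x,x')$, write $\|\ell\|_q$ and $\|\ell\|_{q,M}$ for its population and empirical $L^q$ norms. The next lemma is a standard covering argument.

\begin{lem}\label{lem:sample}
Let $q\ge1$ and $\Gamma,\Lambda_0\ge1$. Let $\ell_\vartheta\ge0$, $\vartheta\in\Theta\subset[-1,1]^P$, satisfy $\|\ell_\vartheta\|_{2q}\le\Gamma$ and $|\ell_\vartheta-\ell_{\vartheta'}|\le\Psi|\vartheta-\vartheta'|_\infty$ for a function $\Psi$ with $\|\Psi\|_q\le\Lambda_0$. Then, for $\varrho\in(0,1)$, with probability at least $1-\varrho$ and for all $\vartheta$,
\[
 \|\ell_\vartheta\|_q\le\|\ell_\vartheta\|_{q,M}+C\Gamma\Delta^{1/(2q)},\qquad
 \Delta:=\frac{P\log(2\Lambda_0M/\varrho)}M .
\]
\end{lem}
\begin{proof}
Take a net in $\Theta$ of mesh $\varrho/(\Lambda_0M)$ with at most $(3\Lambda_0M/\varrho)^P$ points. For $Z\ge0$, the inequality $e^{-y}\le1-y+y^2/2$ shows that the empirical mean of $Z$ falls below $\E Z-z$ with probability at most $\exp(-Mz^2/(2\E Z^2))$. Taking $Z=\ell_\vartheta^q$ and a union bound proves the claim on the net, with probability at least $1-\varrho/2$. By Markov's inequality, $\|\Psi\|_{q,M}\le2\Lambda_0/\varrho$ with probability at least $1-\varrho/2$. Passing from the net to $\Theta$ then costs at most $3/M$.
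\end{proof}

For the usual squared loss we obtain the following a posteriori bound. It applies to any class of kernel expansions or networks satisfying its hypotheses.

\begin{cor}\label{cor:emp}
Assume \textnormal{(A1)} and \textnormal{(A2)}. Let $\varphi_\vartheta$, $\vartheta\in\Theta\subset[-1,1]^P$, be trial functions for which $|r|$, $|e|$ and the Lipschitz constant of $e$ are at most $\Gamma$, where $\Gamma\ge1$. Suppose that $\ell_\vartheta=(r(\varphi_\vartheta)(t,x)^2+e(\varphi_\vartheta)(x')^2)^{1/2}$ satisfies the Lipschitz condition of Lemma~\ref{lem:sample} with $q=2$. Then, with probability at least $1-\varrho$ and for all $\vartheta$,
\[
 \Err(\varphi_\vartheta)\le C\Gamma\Bigl(\Gamma^{-2}\|\ell_\vartheta\|_{2,M}^2+\Delta^{1/2}\Bigr)^{1/(3p)} .
\]
\end{cor}
\begin{proof}
Both $\|r\|_p$ and $\|e\|_{p,T}$ are at most $\Gamma\min\{1,\|\ell_\vartheta\|_2/\Gamma\}^{2/p}$. Apply Theorem~\ref{thm:res}\,(ii) and Lemma~\ref{lem:sample}.
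\end{proof}

Compared with \cite{Nak}, the exponent no longer depends on $d$, and no derivative of order higher than two is constrained.

\subsection{Convergence with polynomially many unknowns}\label{sec:4.3}

Assume (A1)--(A3), and let $s_0=1$ and $d\ge2$. Let $\mathcal P_{k,n}$ be the space of continuous functions on $[0,T]\times\R^d$ that are polynomials of degree at most $k+1$ in $(t,x)$ on each of $n$ equal time intervals. It is the native space of a piecewise polynomial kernel. Its elements are also networks with activations $z^+$ and $(z^+)^2$ in which only the output layer varies. Put
\begin{gather*}
 \|\varphi\|_*:=\|Y(\varphi)\|_{2p}+\|(\varphi,D\varphi,D^2\varphi)(T,\cdot)\|_{2p,T},\\
 \ell(\varphi)(t,x,x'):=|r(\varphi)(t,x)|+\bigl(|e(\varphi)|+|De(\varphi)|+|D^2e(\varphi)|\bigr)(x').
\end{gather*}

\begin{lem}[approximation]\label{lem:approx}
For $\varepsilon\in(0,\frac12)$ there are $k\le\varepsilon^{-C}$, $n\le d^{\varepsilon^{-C}}$ and $\varphi\in\mathcal P_{k,n}$ with $\|v-\varphi\|_*\le\varepsilon$. The integers $k,n$ depend only on $\varepsilon,d,\lambda,C_1,T$.
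\end{lem}
\begin{proof}
Let $h_{\mathbf j}(t,x)$ be the monic Hermite polynomials for $\gamma^t$, indexed by multi-indices $\mathbf j$. They satisfy $\cD h_{\mathbf j}=0$. Expand $v=\sum c_{\mathbf j}(t)h_{\mathbf j}$, and let $v_j$ be the part of degree $j$. Since $c_{\mathbf j}=\int D^{\mathbf j}v\,d\gamma^t/\mathbf j!$, the coefficients of $\cD v$ are $c_{\mathbf j}'$.

Let $\mathcal T_z$ be the Mehler operator, which multiplies the part of degree $j$ by $z^j$. Then $\Phi(z):=\sum_jz^jv_j=\mathcal T_zv$ satisfies
\[
 Y(\Phi(z))=(\mathcal T_z\cD v,\ z\mathcal T_zDv,\ z^2\mathcal T_zD^2v),
\]
and the analogous identities hold for $g,Dg,D^2g$ at time $T$.

Step 1. Let $\delta\in(0,\frac12)$ and $r=\delta(1+t)$. Two points with law $\gamma^t$ and correlation $1-\delta$ arise by adding independent Brownian increments of duration $r$ to a common point. For $t\ge r$, \eqref{eq:EK2} therefore gives
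\[
 \|(\mathcal T_{1-\delta}Y-Y)(t,\cdot)\|_{L^2(\gamma^t)}\le C(\delta/(T-t))^\alpha .
\]
At time $T$, (A3) and the Gaussian Poincar\'e inequality give the bound $C\sqrt\delta$ for $g,Dg,D^2g$. All these functions are bounded, so
\[
 \|\Phi(1-\delta)-v\|_*\le C\delta^{\alpha/(2p)} .
\]

Step 2. By the theorem of Weissler and Epperson \cite{Epp,Wei}, $\mathcal T_z$ is a contraction on Gaussian $L^q$, $q\ge2$, in every dimension, for $z$ in the lens
\[
 \Bigl|z\pm i\frac{q-2}{2\sqrt{q-1}}\Bigr|\le\frac q{2\sqrt{q-1}} .
\]
By Gaussian randomization, the same holds for Hilbert-valued functions. Take $q=2p$. The lens has vertices $\pm1$. For a small $\kappa=\kappa(p)>0$ it contains the image of the unit disc under $\chi(w)=\tanh(\kappa\operatorname{artanh}w)$. Thus $\|\Phi(\chi(w))\|_*\le C$ on the disc, and by Cauchy's formula the Taylor coefficients of $\Phi\circ\chi$ have norm at most $C$.

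The point $w_0=\chi^{-1}(1-\delta)$ satisfies $1-w_0\ge(\delta/2)^{1/\kappa}$. Let $\varphi_0$ be the Taylor polynomial of $\Phi\circ\chi$ of order $k$, evaluated at $w_0$. Since $\chi(0)=0$ and $|\chi|\le1$, we have $\varphi_0=\sum_{j\le k}a_jv_j$ with real $|a_j|\le k+1$. Moreover,
\[
 \|\varphi_0-\Phi(1-\delta)\|_*\le Cw_0^{k+1}/(1-w_0).
\]
Taking $\delta=\varepsilon^C$, and then $k\le\varepsilon^{-C'}$ large enough, gives $\|v-\varphi_0\|_*\le\varepsilon/2$.

Step 3. The number $c_{\mathbf j}'(t+r)$ is the $\mathbf j$th coefficient, at time $t$, of $P_r[\cD v(t+r,\cdot)]$. As $1+t\ge1$, each coefficient of a function is bounded by its sup norm. By Theorem~\ref{thm:EK},
\[
 |c_{\mathbf j}'|\le C,\qquad|c_{\mathbf j}'(t+r)-c_{\mathbf j}'(t)|\le C(r/(T-t))^\alpha .
\]
Replace each $c_{\mathbf j}$ in $\varphi_0$ by its piecewise linear interpolant on $n$ equal intervals, and call the result $\varphi\in\mathcal P_{k,n}$. This changes $c_{\mathbf j}$ by at most $C/n$, and changes $c_{\mathbf j}'$ by at most $Cn^{-\alpha/(2p)}$ in $L^{2p}(0,T)$. There are at most $(d+1)^k$ multi-indices. By hypercontractivity, the $L^{2p}(\gamma^t)$ norms of $h_{\mathbf j}$, $Dh_{\mathbf j}$ and $D^2h_{\mathbf j}$ are at most $(Ck)^{Ck}$. Hence $\|\varphi-\varphi_0\|_*\le(Ckd)^{Ck}n^{-\alpha/(2p)}$. This is at most $\varepsilon/2$ for some $n\le d^{\varepsilon^{-C}}$.
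\end{proof}

We can now prove convergence of the method without any hypothesis on the solution.

\begin{thm}\label{thm:conv}
Assume \textnormal{(A1)}--\textnormal{(A3)}, $s_0=1$ and $d\ge2$. There are $C$ and $\Gamma$, depending only on $\lambda,C_1,T$, with the following property. For every $\varepsilon\in(0,\frac12)$ there are $k,n,M$, depending only on $\varepsilon,d,\lambda,C_1,T$, with
\[
 \dim\mathcal P_{k,n}+M\le d^{\varepsilon^{-C}},
\]
such that, with probability at least $1-\varepsilon$, every $\varepsilon$-optimal solution $\hat\varphi$ of
\[
 \text{minimize}\ \ \|\ell(\varphi)\|_{p,M}\quad\text{subject to}\quad\varphi\in\mathcal P_{k,n},\ \ \|\varphi\|_*\le\Gamma
\]
satisfies $\Err(\hat\varphi)\le C\varepsilon$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:EK} we can choose a constant $\Gamma\ge\|v\|_*+1$. Take $k,n$ and $\varphi^*$ from Lemma~\ref{lem:approx} with accuracy $\varepsilon^2$. Then $\varphi^*$ is feasible. Since $r(v)=0$, we have $\|\ell(\varphi)\|_{2p}\le C\|\varphi-v\|_*$ for every $\varphi\in\mathcal P_{k,n}$. By Markov's inequality, $\|\ell(\varphi^*)\|_{p,M}\le C\varepsilon$ with probability at least $1-\varepsilon/2$. On this event, $\|\ell(\hat\varphi)\|_{p,M}\le C\varepsilon$.

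Let $P=\dim\mathcal P_{k,n}\le n(d+2)^{k+1}$, and let $(\phi_i)$ be an Auerbach basis for $\|\cdot\|_*$. Every feasible function has the form $\Gamma\sum_i\vartheta_i\phi_i$ with $\vartheta\in[-1,1]^P$. Thus Lemma~\ref{lem:sample} applies with $q=p$, moment bound $C$, $\Lambda_0=CP$ and $\varrho=\varepsilon/2$. For $M=\lceil P^2\varepsilon^{-C}\rceil$ it gives $\|\ell(\hat\varphi)\|_p\le C\varepsilon$. Theorem~\ref{thm:res}\,(i) completes the proof.
\end{proof}

\end{document}
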